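\documentclass[a4paper,10pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand \n{\nabla}
\newcommand \cO{\mathcal O}
\newcommand \cP{\mathcal P}
\newcommand \cU{\mathcal U}
\newcommand \cW{\mathcal W}
\newcommand \bL{\bar\Lambda}
\newcommand \rk{\operatorname{rk}}
\newcommand \Ker{\operatorname{Ker}}
\newcommand \Tr{\operatorname{Tr}}
\newcommand \Span{\operatorname{Span}}
\def\<{\langle}
\def\>{\rangle}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{problem*}{Hyperbolic Rank Rigidity Problem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Hyperbolic rank rigidity without pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

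\begin{abstract}
A complete Riemannian manifold has {\it higher hyperbolic rank} if every geodesic
carries a normal Jacobi field making sectional curvature $-1$ with it. Closed
manifolds with this property are known to be locally symmetric when $\sec \le -1$
\cite{Ham} and when $-1 \le \sec \le -\frac14$ \cite{CNS}. We remove the pinching
from the second result: a complete manifold of finite volume and higher hyperbolic
rank, with $-1 \le \sec \le 0$, is locally rank-one symmetric. The same holds with
any upper curvature bound less than $3$. The proof constructs a Clifford structure
from the extremal eigenspaces of the Jacobi operator.
\end{abstract}

\section{Introduction}
\label{s:intro}

Let $M^n$, $n \ge 2$, be a complete connected Riemannian manifold with the curvature
tensor $R(X,Y) = [\n_X, \n_Y] - \n_{[X,Y]}$. The {\it Jacobi operator} of a vector $X$
is $R_XY = R(Y,X)X$. If $\sec \ge -1$, then $-1$ is the least value which an
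eigenvalue of $R_X$, $\|X\|=1$, can take. We study the manifolds on which this value
is attained along every geodesic.

\begin{definition}
The manifold $M^n$ has {\it higher hyperbolic rank} if along every geodesic
$\gamma: \mathbb R \to M^n$ there is a nonzero Jacobi field $s \perp \gamma'$ such
that $\sec(\gamma'(t), s(t)) = -1$ whenever $s(t) \ne 0$.
\end{definition}

Examples with $\sec \ge -1$ are the hyperbolic spaces over $\mathbb R, \mathbb C,
\mathbb H$ and the Cayley hyperbolic plane, scaled to have minimal curvature $-1$,
and their quotients. The rank rigidity theorem for the Euclidean rank \cite{Bal,BS}
suggests that there are no other closed examples. Under the opposite inequality,
$\sec \le -1$, Hamenst\"adt \cite{Ham} proved that a closed manifold of higher
hyperbolic rank is locally symmetric. For the lower bound, the question is as follows
(see \cite[Section 7]{Con} and \cite{CNS}).

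\begin{problem*}
Is a closed manifold of higher hyperbolic rank, with $-1 \le \sec \le 0$, locally
symmetric?
\end{problem*}

Constantine \cite{Con} gave an affirmative answer for manifolds of Euclidean rank one
which are either odd-dimensional, or have curvature pinched close to $-1$. Connell,
Nguyen and Spatzier did so when $-1 \le \sec \le -\frac14$ \cite{CNS}, and also proved
a local rigidity theorem near the symmetric metrics \cite{CNS2}. In dimension three,
Lin \cite{Lin} treated manifolds of finite volume, with no curvature bounds. The
argument of \cite{Con} rests on the dynamics of the frame flow. The recent ergodicity
theorems for that flow \cite{CLMS,ZZ} assume at least strict quarter-pinching, so they
do not go beyond the range of \cite{CNS}.

We solve the Problem in all dimensions. Compactness can be relaxed, and some positive
curvature can be allowed:

\begin{theorem*}
Let $M^n$ be a complete Riemannian manifold of finite volume, with $\sec \ge -1$ and
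$\sup \sec < 3$. If $M^n$ has higher hyperbolic rank, then it is locally isometric to
a rank-one symmetric space of noncompact type.
\end{theorem*}

\begin{corollary*}
A closed Riemannian manifold is locally rank-one symmetric under either of the
following assumptions:

1) $-1 \le \sec \le 0$, and the manifold has higher hyperbolic rank.

2) $-1 \le \sec < 0$, and the largest Lyapunov exponent of every closed geodesic
equals $1$.
\end{corollary*}

The link between the hyperbolic rank and the extremal Lyapunov exponent goes back to
\cite{CNS}. The number $3$ enters our proof only in one estimate for Jacobi fields
(Subsection~\ref{ss:rank}). The Problem can also be posed with no upper curvature
bound at all, and we do not settle that version.

The plan of first finding a Clifford structure follows Nikolayevsky's proof of the Osserman Conjecture in
dimension eight \cite{N}. There, all the eigenvalues of the Jacobi operator are
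constant. Polynomial identities for its eigenspaces are reduced modulo a quadratic
form to produce a Clifford structure. The differential identities are then evaluated
on complex isotropic vectors, and on subspaces spanned by them. Here only one
eigenvalue is constant, and the recurrence of the geodesic flow has to make up for the
others. The arithmetic of sums of squares used in \cite{N} is not needed.

In Section~\ref{s:thm}, we state two Propositions and derive the Theorem from them.
Proposition~\ref{p1}, which gives the Clifford structure, is proved in
Section~\ref{s:p1}. The Lemmas used up to that point are proved in
Section~\ref{s:lemmas}, together with the second part of the Corollary.
Section~\ref{s:p2} contains the proof of Proposition~\ref{p2}, which determines the
remaining eigenvalues of the Jacobi operator.

\section{The Clifford structure. Proof of the Theorem}
\label{s:thm}

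From now on, $M = M^n$ satisfies the assumptions of the Theorem. Shift the curvature
tensor by a tensor of constant curvature:
$$
K(X,Y)Z = R(X,Y)Z + \<Y,Z\>X - \<X,Z\>Y, \qquad K_XY = K(Y,X)X .
$$
The operators $K_X$ are positive semidefinite, and $\<K_XY,Y\> = \<K_YX,X\>$. Hence
\begin{equation}\label{eq:dual}
K_XY = 0 \iff K_YX = 0 .
\end{equation}
Let $SM$ be the unit tangent bundle. For $v \in SM$, let $v(t)$ be the velocity of the
geodesic with $v(0)=v$. A prime denotes the covariant derivative along that geodesic.
A normal Jacobi field satisfies
\begin{equation}\label{eq:jac}
s'' = s - K_{v(t)}s .
\end{equation}
We call $v$ {\it recurrent} if it is a limit point of $v(t)$ both for
$t \to +\infty$ and for $t \to -\infty$. As the volume is finite, the recurrent
vectors are dense in $SM$.

Following \cite{CNS}, let $E(v)$ be the space of those $w \perp v$ whose parallel
extension $w(t)$ satisfies $K_{v(t)}w(t)=0$ for all $t \in \mathbb R$. Set
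$$
\Pi(v) = \mathbb R v \oplus E(v), \qquad \nu(v) = \Pi(v)^\perp, \qquad
r = \dim E(v), \qquad m = \dim \nu(v),
$$
and let $\pi_\nu$ be the orthogonal projection to $\nu(v)$. All three subspaces are
parallel along the geodesic and are invariant under $K_v$.

\begin{lemma}\label{l:E}
For every $v \in SM$, $E(v) \ne 0$. There is an open, dense, flow-invariant set
$\cO \subset SM$ on which $r$ is locally constant and $E$ is smooth.
\end{lemma}

\begin{definition}
Let $v(\varepsilon)$ be a curve in $\cO$, and let
$w(\varepsilon) \in E(v(\varepsilon))$. At $\varepsilon=0$, let $Y$ be the velocity of
the base point, and let $Dv, Dw$ be the covariant derivatives. The vector
$\pi_\nu Dw$ depends only on $(Y, Dv)$ and on $w = w(0)$, and is linear in each. We
define operators $A_w : v^\perp \to \nu(v)$ and $B_w: T_xM \to \nu(v)$ by
\begin{equation}\label{eq:AB}
\pi_\nu Dw = A_w (Dv) + B_w Y .
\end{equation}
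\end{definition}

Let $\cP$ be the manifold of pairs $(v,w)$ with $v \in \cO$, $w \in E(v)$, $\|w\|=1$.
For $(v,w) \in \cP$, introduce the following operators on $\nu(v)$:
$$
A = A_w|_\nu, \quad B = B_w|_\nu, \quad C = A - A^\top, \quad k = K_v|_\nu, \quad
F = \pi_\nu K(w,v)|_\nu .
$$
As in \cite{N}, the proof has two steps.

\begin{proposition}\label{p1}
At every point of $\cP$,
\begin{equation}\label{eq:cliff}
A^2 = -I, \qquad B^2 + CF = I, \qquad BC + CB^\top = 0 .
\end{equation}
\end{proposition}

By polarization, $A_uA_w + A_wA_u = -2\<u,w\>I$ on $\nu(v)$ for all $u, w \in E(v)$.
So $\nu(v)$ is a module over the Clifford algebra of $E(v)$. In contrast to the
Osserman case, the generators are not known in advance to be skew-symmetric.

\begin{proposition}\label{p2}
For every $v \in \cO$, $k = \frac34 I$.
\end{proposition}

\begin{proof}[Proof of the Theorem]
By Proposition~\ref{p2}, $K_v = \frac34 \pi_\nu$ on $\cO$. This operator is parallel
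along the geodesic, so $(\n_vR)(\,\cdot\,,v)v = 0$ on $\cO$, and by continuity on $SM$.
It is well known that this implies $\n R=0$ (see \cite[Ch.~2]{Besse}). Also,
$K_v \le \frac34 I$ for all $v \in SM$, so that $\sec \le -\frac14$. A locally
symmetric space of negative curvature has rank one.
\end{proof}

Both Propositions are trivial where $m=0$, so we assume $m>0$.

\section{Proof of Proposition~\ref{p1}}
\label{s:p1}

We first collect the equations obtained by differentiating $K_vw=0$. The last
assertion of (i) has a counterpart for the spherical rank in \cite{SSS}.

\begin{lemma}\label{l:str}
Let $(v,w) \in \cP$.

\emph{(i)} $K(y_1,y_2)y_3=0$ for all $y_1,y_2,y_3 \in \Pi(v)$. The operator $A_w$
vanishes on $E(v)$, and $B_w$ vanishes on $\Pi(v)$. Moreover, $\Pi(\tilde v) = \Pi(v)$
for all unit $\tilde v \in \Pi(v)$ close to $v$, locally uniformly in $v$.

\emph{(ii)} The formula $by = K(y,v)w$ defines an operator on $\nu(v)$, with
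$b^\top y = K(y,w)v$, and
\begin{equation}\label{eq:alg}
3b = kA + 2A^\top k, \qquad F = b - b^\top = \tfrac13 (A^\top k - kA), \qquad
K_w|_\nu = A^\top k A .
\end{equation}

\emph{(iii)} Along the curve $(v(t),w(t))$,
\begin{equation}\label{eq:ode}
A' = -B, \qquad A'' = A - Ak + b .
\end{equation}
\end{lemma}

A tangent vector $(Y,Dv)$ to $\cO$ at $v$ determines a vector $s = \pi_\nu Y$ and a
linear map $\sigma : \Pi(v) \to \nu(v)$, the derivative of the subspace $\Pi$: for a
section $y$ of $\Pi$, $\sigma y = \pi_\nu Dy$. By \eqref{eq:AB} and
Lemma~\ref{l:str}(i), the pairs $(s,\sigma)$ which arise in this way form the space
$$
\cW(v) = \{ (s,\sigma) \; : \; \sigma u = A_u \sigma v + B_u s
\quad \text{for all } u \in E(v) \} .
$$
It has dimension $2m$, and $(s,\sigma v) \in \nu \oplus \nu$ are coordinates on it. For
$y \in \Pi(v)$ and $(v,w) \in \cP$, define skew-symmetric forms on $\cW(v)$ by their
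values on $(s,\sigma), (\tilde s,\tilde\sigma)$:
$$
\omega_y = \<s, \tilde\sigma y\> - \<\sigma y, \tilde s\>, \qquad
\tau = \<\sigma v, \tilde\sigma w\> - \<\sigma w, \tilde\sigma v\> - \<s, F\tilde s\>.
$$

\begin{lemma}\label{l:rank}
At every point $(v,w) \in \cP$, $\rk (\omega_w + \tau) \le m$.
\end{lemma}

We extend this inequality to a complex cone, in the same way as identities are
extended to isotropic vectors in \cite{N}. Families of $2$-forms which have half rank
along a conic are familiar from hyperk\"ahler geometry \cite{HKLR}.

For small $\theta$, let
$$
v_\theta = \cos\theta \, v + \sin\theta \, w, \qquad
w_\theta = -\sin\theta \, v + \cos\theta \, w .
$$
By Lemma~\ref{l:str}(i), $\Pi(v_\theta) = \Pi(v)$, so $(v_\theta,w_\theta) \in \cP$.
Extend $w$ to a local unit section of $E$. Then the local map $v \mapsto v_\theta$ of
$\cO$ changes neither the base point nor $\Pi$. Differentiating it, we get
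$\cW(v) \subset \cW(v_\theta)$, and these spaces coincide, as both have dimension $2m$.
The form $\tau$ depends only on the oriented plane $v \wedge w$. Hence
Lemma~\ref{l:rank}, applied at $(v_\theta,w_\theta)$, shows that
\begin{equation}\label{eq:pencil}
\rk (z_0 \omega_v + z_1 \omega_w + z_2 \tau) \le m
\end{equation}
for $(z_0,z_1,z_2) = (-\sin\theta, \cos\theta, 1)$. The minors of order $m+1$ of this
matrix are homogeneous polynomials which vanish on an arc of an irreducible conic.
They are therefore divisible by $z_0^2+z_1^2-z_2^2$, and \eqref{eq:pencil} holds on the
whole complex cone $z_0^2+z_1^2=z_2^2$.

The form $\omega_v$ is the standard symplectic form on $\nu \oplus \nu$. Define
operators $T_1,T_2$ by $\omega_w = \omega_v(\,\cdot\,,T_1\,\cdot\,)$ and
$\tau = \omega_v(\,\cdot\,,T_2\,\cdot\,)$. Substituting $\sigma w = A\sigma v + Bs$, we
find
$$
T_1 = \begin{pmatrix} A^\top & 0 \\ B - B^\top & A \end{pmatrix}, \qquad
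T_2 = - \begin{pmatrix} B & C \\ F & B^\top \end{pmatrix}.
$$
At the points $(\pm i,1,0)$, the inequality \eqref{eq:pencil} says that both
$(\pm i)$-eigenspaces of $T_1$ have dimension at least $m$. So $T_1^2=-I$. In the same
way, the points $(\pm1,0,1)$ give $T_2^2=I$. The equations \eqref{eq:cliff} are the
lower right block of the first identity and the two upper blocks of the second one.
\qed

\section{Proof of Lemma~\ref{l:E}, Lemma~\ref{l:str} and Lemma~\ref{l:rank}}
\label{s:lemmas}

\subsection{Proof of Lemma~\ref{l:E}}

This is a standard argument in rank rigidity (compare \cite{CNS}). The set of pairs
$(v,w)$ with $w \in E(v)$ is closed, so $\dim E$ is upper semicontinuous. It is
therefore sufficient to show that $E(v) \ne 0$ for a recurrent $v$.

Let $s \ne 0$ be a normal Jacobi field with $\<K_{v(t)}s,s\>=0$. Then $K_{v(t)}s=0$,
so by \eqref{eq:jac}, $s = e^tu_1 + e^{-t}u_2$, with $u_1, u_2$ parallel. If $u_1=0$,
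then $u_2(0) \in E(v)$. Otherwise, choose $t_i \to +\infty$ such that $v(t_i) \to v$ and
$u_1(t_i) \to w \ne 0$. As the curvature is bounded,
$K_{v(t)}u_1 = -e^{-2t}K_{v(t)}u_2$ tends to zero when $t \to +\infty$. Then
$K_{v(t)}w(t) = \lim K_{v(t_i+t)}u_1(t_i+t) = 0$ for every $t$, that is, $w \in E(v)$.

Let $\cO$ be the set of points near which $\dim E$ is constant. It is open and
flow-invariant, and it is dense by semicontinuity. Consider the positive semidefinite
form $w \mapsto \int_{-T}^T \<K_{v(t)}w(t),w(t)\>\,dt$ on $v^\perp$. It depends smoothly
on $v$, and its kernel contains $E(v)$. Given $v_0 \in \cO$, choose $T$ so large that
the kernel at $v_0$ equals $E(v_0)$. The dimension of the kernel cannot be greater at
nearby points. So near $v_0$, the kernel equals $E(v)$ and has constant dimension, which
shows that $E$ is smooth. \qed

\subsection{Proof of Lemma~\ref{l:str}}

For the moment, define $by = \pi_\nu K(y,v)w$ for all $y \perp v$. Take a variation by
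unit speed geodesics with a normal Jacobi field $s$, and extend $w$ to a section of $E$
which is parallel along each of these geodesics. Its derivative across the variation
satisfies $(Dw)' = R(v,s)w$. Projecting to $\nu$ and using \eqref{eq:AB}, we get
$(A_ws' + B_ws)' = -bs$. At any given time, $s$ and $s'$ can be arbitrary vectors of
$v^\perp$. So by \eqref{eq:jac},
\begin{equation}\label{eq:odefull}
A_w' = -B_w, \qquad A_w'' = A_w - A_wK_v + b \qquad \text{on } v^\perp .
\end{equation}
This proves (iii). Also, $B_wv=0$, as $E$ is parallel along the geodesic.

By \eqref{eq:dual}, $K(w,v)v = K(v,w)w = 0$ for all $w \in E(v)$. Differentiate these
equations, with the base point fixed and with $Dv = y$:
\begin{gather}
K_vA_wy + K(w,y)v + K(w,v)y = 0, \label{eq:d1}\\
K_wy + K(v,Dw)w + K(v,w)Dw = 0. \label{eq:d2}
\end{gather}

Let $u \in E(v)$, and denote $q = K(u,v)w$. Polarizing $K(v,w)w=0$ in $w \in E(v)$, we
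get $K(v,w)u = q$. Then $K(w,u)v=-2q$ by the first Bianchi identity, and \eqref{eq:d1}
gives $K_vA_wu = 3q$. By \eqref{eq:odefull}, the field $Z(t) = A_{w(t)}u(t)$, with
$u(t)$ parallel, satisfies
$$
Z'' = Z + \tfrac13 K_{v(t)}Z, \qquad \text{and so} \qquad (\|Z\|^2)'' \ge 2\|Z\|^2 .
$$
If $v$ is recurrent, then the convex function $\|Z\|^2$ is bounded along two sequences
tending to $+\infty$ and $-\infty$. It is therefore constant, and $Z=0$. By continuity,
$A_wu=0$ everywhere on $\cP$. It follows that $q=0$, and $B_wu=0$ by
\eqref{eq:odefull}.

Now take $y=u$ in \eqref{eq:d2}. As $Dw \in \Pi(v)$, the last two terms vanish, so
$K(u,w)w=0$ for all $u,w \in E(v)$. Then the restriction of $K$ to $E(v)$ is totally
skew-symmetric, and so is zero by the Bianchi identity. Thus $K$ vanishes on $\Pi(v)$.

As $A_w$ vanishes on $E(v)$, the subspace $\Pi$ is constant along every curve in
$\cO \cap S_xM$ which is tangent to the distribution $E$. The curves of this kind
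starting at $v$ lie in the $r$-dimensional unit sphere of $\Pi(v)$. Since $E$ is smooth
and has rank $r$, they fill a neighbourhood of $v$ in that sphere, of a locally uniform
size. This proves (i).

Let $y \in \nu(v)$. By (i) and the symmetries of $K$, the vectors $K(y,v)w$, $K(y,w)v$
and $K(w,v)y$ lie in $\nu(v)$. They equal $by$, $b^\top y$ and $Fy$, respectively, and
$F = b-b^\top$ is the Bianchi identity. Equation \eqref{eq:d1} now reads
$kA = b^\top - F = 2b^\top - b$. Transposing, we get $A^\top k = 2b - b^\top$, and the
first two equations of \eqref{eq:alg} follow. Finally, \eqref{eq:d2} reads
$K_w|_\nu = (b+F)A = A^\top kA$. \qed

\subsection{Proof of Lemma~\ref{l:rank}}\label{ss:rank}

Identify $\cW(v)$ with the space of Jacobi fields taking values in $\nu$, by
$(s, \sigma v) = (s(0),s'(0))$. Let $\Phi_t : \cW(v) \to \cW(v(t))$ be the map
$(s(0),s'(0)) \mapsto (s(t),s'(t))$. We use the norm whose square is
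$N = \|s\|^2+\|s'\|^2$.

\vskip .2cm
{\it Step 1. If $v \in \cO$ is recurrent, then $e^{-t}\|\Phi_t\| \to 0$ as
$t \to +\infty$.} By \eqref{eq:jac},
$$
N - \tfrac12 N' = \|s - s' - \tfrac12 ks\|^2 + \<(k - \tfrac14k^2)s,s\> .
$$
The eigenvalues of $k$ lie in $[0,4)$, since $-1 \le \sec <3$. So $e^{-2t}N$ is
nonincreasing, and on an interval on which it is constant, $ks=0$ and $s'=s$.

We claim that for some $T>0$, the map $\Phi_{2T}: \cW(v(-T)) \to \cW(v(T))$ has norm
less than $e^{2T}$. Otherwise, for every $T$ there is a field with $N(0)=1$ for which
$e^{-2t}N$ is constant on $[-T,T]$. A limit of such fields satisfies $ks=0$ and $s'=s$
on $\mathbb R$. Then $e^{-t}s$ is a nonzero parallel field lying both in $E$ and in
$\nu$, which is a contradiction.

By continuity, the above norm is at most $c\,e^{2T}$, with a fixed $c<1$, for all the
vectors in a neighbourhood of $v$. The orbit of $v$ visits that neighbourhood at the
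midpoints of infinitely many disjoint intervals of length $2T$ in $[0,\infty)$. Each of
them reduces $e^{-t}\|\Phi_t\|$ by the factor $c$.

\vskip .2cm
{\it Step 2. The form $\alpha = \omega_w+\tau$ satisfies $\Phi_t^*\alpha = e^t\alpha$,}
where on the left-hand side $\alpha$ is taken at $(v(t),w(t))$. Consider the $1$-form
$\eta = \<Y + Dv, w\>$ on $\cP$, with $Y$ the projection of a tangent vector to $M$.
Under the flow $(v,w) \mapsto (v(t),w(t))$, the pair $(Y,Dv)$ evolves as $(s,s')$ for a
Jacobi field $s$. As $R_vw=-w$, we have $\<s+s',w\>' = \<s+s',w\>$. So the flow
multiplies $\eta$, and hence $d\eta$, by $e^t$. On two tangent vectors,
$$
d\eta = \<Dw, \tilde Y + \tilde Dv\> - \<\tilde Dw, Y + Dv\> + \<R(Y,\tilde Y)v,w\> .
$$
An element $(s,\sigma) \in \cW(v)$ is represented by a tangent vector to $\cP$ with
$Y=s$, $Dv = \sigma v$, $\pi_\nu Dw = \sigma w$, and the flow takes it to a
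representative of $\Phi_t(s,\sigma)$. On such vectors $d\eta=-\alpha$, since
$\<R(s,\tilde s)v,w\> = \<s,F\tilde s\>$.

\vskip .2cm
{\it Step 3.} Let $v \in \cO$ be recurrent, with $v(t_i) \to v$, $t_i \to +\infty$. The
norms of $\alpha$ at the points $(v(t_i),w(t_i))$ are bounded by a constant $c_1$. The
map $\Phi_{t_i}$ is symplectic, so its singular values come in reciprocal pairs. Hence
there is an $m$-dimensional subspace $S_i \subset \cW(v)$ on which $\Phi_{t_i}$ does not
increase the norm. For unit vectors $\xi \in S_i$ and $\tilde\xi \in \cW(v)$, Steps 1
and 2 give
$$
|\alpha(\xi,\tilde\xi)| \le c_1 e^{-t_i} \|\Phi_{t_i}\| \to 0 .
$$
So any limit of the subspaces $S_i$ lies in $\Ker\alpha$, and $\rk\alpha \le m$. This
condition is closed, and therefore holds everywhere on $\cP$. \qed

\begin{remark}
The claim in Step 1 does not use the assumption on the rank, nor the fact that
$v \in \cO$. This gives the second part of the Corollary. Indeed, if $v$ is periodic
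and $E(v)=0$, then we can take $T$ to be a multiple of the period, and all the Lyapunov
exponents of $v$ are less than $1$. So $E(v) \ne 0$ for all periodic $v$. On a closed
manifold of negative curvature these are dense, hence $E(v) \ne 0$ for all $v$. The
Jacobi fields $e^tw(t)$, $w \in E(v)$, then show that the manifold has higher hyperbolic
rank.
\end{remark}

\section{Proof of Proposition~\ref{p2}}
\label{s:p2}

We extend the scalar product and all the tensors to $T^{\mathbb C}M$ by complex
multilinearity. Orthogonal complements refer to this bilinear scalar product. We also
write $B$ for $B_w$, which is zero on $\Pi$. By \eqref{eq:cliff} and \eqref{eq:ode},
\begin{equation}\label{eq:anti}
AB = -BA, \qquad AC = -(I+AA^\top),
\end{equation}
so, in particular, $C$ is invertible. The last equation of \eqref{eq:cliff} says that
$BC$ is symmetric. Let $\nu^{\pm} \subset \nu^{\mathbb C}$ be the $(\pm i)$-eigenspaces
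of $A$. Then $\nu^- = \{y+iAy \,:\, y \in \nu\}$.

To a point $(v,w) \in \cP$ we assign the isotropic vector $p = v+iw$. This is the usual
way to describe a great circle fibration by a submanifold of a complex quadric (see
\cite{McK}). The manifold $\cP$ is covered by connected open sets $\cU$, each of which is
a product, compatible with the projection to $M$, of an open subset of $M$ and a
connected fibre $\cU_x$. Fix such a set and let
$$
V_x = \{ \lambda(v+iw) \, : \, (v,w) \in \cU_x, \ \lambda>0 \}, \qquad
\Lambda_x = \Span_{\mathbb C}V_x, \qquad \mathcal D_x = \Lambda_x \cap T_xM .
$$
The function $\dim\Lambda_x$ is lower semicontinuous, so it is locally constant on an
open dense set. It is sufficient to prove the Proposition over that set. We can
therefore assume that $\Lambda$ is a smooth subbundle of $T^{\mathbb C}M$, of a constant
complex codimension $j$.

\begin{lemma}\label{l:iso}
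Let $(v,w) \in \cU_x$ and $p=v+iw$.

\emph{(i)} $V_x$ is a connected complex submanifold, whose tangent space at $p$ is
$$
T_p = \nu^- \oplus \{ y \in \Pi^{\mathbb C} \, : \, \<y,p\>=0 \}.
$$
Moreover, $\Lambda+\bL = T^{\mathbb C}M$, so that $\mathcal D$ is a smooth distribution
of rank $d = n-2j$. If $r \ge 2$, then $j=0$.

\emph{(ii)} If $P$ is a section of $\Lambda$ with $P(x)=p$, then
$\n_YP \equiv iBY \pmod \Lambda$ for all $Y \in T_x^{\mathbb C}M$.

\emph{(iii)} For all $Y \in \bL_x$, $K_pY=0$ and $BY \in \nu^-$.

\emph{(iv)} For all $Z \in \mathcal D_x$, the vector $y = \pi_\nu Z$ satisfies
\begin{equation}\label{eq:nu0}
By = 0, \qquad (kA+A^\top k)y=0 .
\end{equation}
\end{lemma}

\begin{proof}
(i) The formula for $T_p$ follows from \eqref{eq:AB} and Lemma~\ref{l:str}(i). A real
submanifold all of whose tangent spaces are complex is a complex submanifold. Clearly,
$T_p \subset \Lambda_x$ and $T_p+\bar T_p = T_x^{\mathbb C}M$. By Lemma~\ref{l:str}(i),
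$V_x$ contains a neighbourhood of $p$ in the isotropic cone of $\Pi^{\mathbb C}$. If
$\dim\Pi \ge 3$, that neighbourhood spans $\Pi^{\mathbb C}$, so $\bar p \in \Lambda_x$.
As this holds for every $p$, we get $\bL=\Lambda$, and $j=0$.

(ii) Along a curve $x(\varepsilon)$ with the initial velocity $Y$, identify the tangent
spaces by parallel translation. We get a smooth family of complex submanifolds
$V_{x(\varepsilon)}$. Let $\delta_Y(p) \in T_x^{\mathbb C}M/T_p$ be its normal variation.
To compute it, move $v$ by parallel translation. Then $Dw - BY$ lies in $\Pi$ and is
orthogonal to $v$ and $w$, so it belongs to $T_p$. Hence
\begin{equation}\label{eq:delta}
\delta_Y(p) = iBY \bmod T_p .
\end{equation}
We extend $\delta_Y$ to complex $Y$ by linearity. As $\n_YP \bmod \Lambda$ depends only on
$P(x)$, the assertion follows.

(iii) Locally, the submanifolds $V_{x(\varepsilon)}$ are the graphs of holomorphic maps
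depending smoothly on $\varepsilon$. So $\delta_Y$ is a holomorphic section of the normal
bundle of $V_x$. It follows that $\delta_q(p)$ and $K(q,p)p$ are holomorphic in
$(p,q) \in V_x \times \bar V_x$. By Lemma~\ref{l:str}(i), they both vanish when $q=\bar p$.
The set $\{q=\bar p\}$ is a totally real submanifold of maximal dimension in the connected
manifold $V_x \times \bar V_x$, so they vanish identically. Being linear in $q$, they
vanish for all $q \in \bL_x$. It remains to use \eqref{eq:delta} and the equality
$T_p \cap \nu^{\mathbb C} = \nu^-$.

(iv) By (iii), $BZ$ is a real vector in $\nu^-$, hence is zero. The imaginary part of the
equation $K_pZ=0$ is $(b+b^\top)y=0$, and $b+b^\top = kA+A^\top k$ by \eqref{eq:alg}.
\end{proof}

By Lemma~\ref{l:iso}(i), there are three possibilities:
\begin{itemize}
\item[(a)] $j=0$;
\item[(b)] $r=1$ and $d=0$;
\item[(c)] $r=1$, $d>0$ and $j>0$.
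\end{itemize}
We show that $k=\frac34I$ in the first two cases, and that the third one does not occur.
Note that if $B=0$ on $\cU$, then $A''=0$, and \eqref{eq:alg}, \eqref{eq:ode} give
\begin{equation}\label{eq:B=0}
3A - 3Ak + kA + 2A^\top k = 0 .
\end{equation}

\subsection{Case (a)}

Here $\mathcal D = TM$. By \eqref{eq:nu0}, $B=0$ and $A^\top k=-kA$ on $\cU$. Denote
$\hat k = AkA^{-1}$. Then \eqref{eq:B=0} takes the form $3\hat k+k=3I$. Conjugating by
$A$, we get $3k+\hat k=3I$. So $k=\frac34I$.

\subsection{Case (b)}

Here $\dim\Lambda_x = n/2 = \dim V_x$, so $V_x$ is open in $\Lambda_x$. Then the subspace
$\Lambda_x$ is isotropic, and so is $\nu^- \subset \Lambda_x$. From $\<y+iAy,y+iAy\>=0$ we
see that $A$ is skew-symmetric on $\cU$, and hence so is $B=-A'$. As $A$ and $B$
anticommute, the operator $BC=2BA$ is skew-symmetric. It is also symmetric, so $B=0$. Now
\eqref{eq:B=0} takes the form $5\hat k-k=3I$. Conjugating by $A$, we get $5k-\hat k=3I$,
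and again $k=\frac34I$.

\subsection{Case (c)}

In this case $m=n-2$. We will obtain two incompatible bounds on $d$. The upper one comes
from the following fact, in which $\rho(j) \le j$ is the Radon--Hurwitz number.

\begin{fact}[\cite{ALP}]\label{f:ALP}
A linear space of real symmetric $2j \times 2j$ matrices, all of whose nonzero elements
are invertible, has dimension at most $\rho(j)+1$.
\end{fact}

\begin{lemma}\label{l:34}
For every unit vector $Z \in \mathcal D_x$, $K_Z \le \frac34I$.
\end{lemma}

\begin{proof}
Let $y(t) \in \nu$ be a smooth field satisfying \eqref{eq:nu0} along a short piece of a
curve $(v(t),w(t))$ in $\cU$. By \eqref{eq:alg}, $Fy=2by=\frac23A^\top ky$. By
\eqref{eq:cliff}, $CFy=y$, and so $B^\top Fy = -C^{-1}BCFy=0$. Differentiating $By=0$, we
get $A''y = -B'y = By'$. Hence the vector
$$
A''y = Ay - Aky + \tfrac13A^\top ky
$$
is orthogonal to $A^\top ky$. As $A^2=-I$, this means that
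$$
\|ky\|^2 + \tfrac13\|A^\top ky\|^2 = \<ky,y\> .
$$
The field $Ay$ also satisfies \eqref{eq:nu0}. Replacing $y$ by $Ay$ interchanges the two
norms and preserves the right-hand side, since $kAy=-A^\top ky$ and $A^\top kAy=ky$. So
$\|ky\|^2=\frac34\<ky,y\>$.

Apply this to $y=\pi_\nu Z$, with $Z$ extended to a section of $\mathcal D$. We find that
$$
\|K_XZ\|^2 = \tfrac34\|X\|^2\<K_XZ,Z\>
$$
for all $X$ in an open cone in $T_xM$. This equation is polynomial, so it holds for all
$X \in T_xM$. As $\<K_XZ,Z\>^2 \le \|K_XZ\|^2$, it follows that
$\<K_ZX,X\> = \<K_XZ,Z\> \le \frac34\|X\|^2$.
\end{proof}

By Lemma~\ref{l:iso}(ii, iii), the bundle $\Lambda$ is parallel in the directions of
$\bL$, and so $\bL$ is parallel in the directions of $\Lambda$. Hence both are parallel in
the directions of $\mathcal D$. In particular, the distribution $\mathcal D$ is totally
geodesic. We have $(\mathcal D^\perp)^{\mathbb C} = \Lambda_1 \oplus \bL_1$, where
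$\Lambda_1 = \Lambda \cap (\mathcal D^\perp)^{\mathbb C}$. Let $J$ be the complex
structure on $\mathcal D^\perp$ whose $i$-eigenspace is $\Lambda_1$. It need not be
orthogonal, but it is parallel in the directions of $\mathcal D$.

For a section $Z$ of $\mathcal D$, let $U_Z$ be the operator on $\mathcal D^\perp$ which
takes $Y$ to the $\mathcal D^\perp$-component of $\n_YZ$. At a point $x$, it depends only
on $Z(x)$, and does so linearly. It interchanges $\Lambda_1$ and $\bL_1$, so it
anticommutes with $J$ and has zero trace. A unit vector $Z \in \mathcal D_x$ extends to a
local unit section of $\mathcal D$ with $\n_ZZ=0$. The Riccati equation for $U=U_Z$ along
its integral curves is
\begin{equation}\label{eq:ric}
U' + U^2 = H, \qquad \text{where} \quad H = (I-K_Z)|_{\mathcal D^\perp}.
\end{equation}
The operator $H$ is symmetric, and $H \ge \frac14I$ by Lemma~\ref{l:34}.

\begin{lemma}\label{l:lower}
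$d \ge j+2$.
\end{lemma}

\begin{proof}
For $P \in \Lambda_x$ and $Q \in \bL_x$, extended to sections, the formulas
$Y \mapsto \n_YP$ and $Y \mapsto \n_YQ$ define linear maps
$$
\Sigma(P): T_x^{\mathbb C}M/\bL \to T_x^{\mathbb C}M/\Lambda, \qquad
\bar\Sigma(Q): T_x^{\mathbb C}M/\Lambda \to T_x^{\mathbb C}M/\bL .
$$
At a point $(v,w) \in \cU_x$, write $B = \beta+\bar\beta$, where $\beta$ takes values in
$\nu^+ \subset \bL$, and $\bar\beta$ in $\nu^- \subset \Lambda$. By Lemma~\ref{l:iso}(iii),
$\beta$ vanishes on $\bL$, and so $\bar\beta$ vanishes on $\Lambda$. In particular,
$\beta^2=\bar\beta^2=0$. By Lemma~\ref{l:iso}(ii), the maps $\Sigma(p)$ and
$\bar\Sigma(\bar p)$ are induced by $i\beta$ and $-i\bar\beta$. Therefore
$$
\Tr B^2 = 2\Tr(\bar\beta\beta) = 2\Tr\bigl(\bar\Sigma(\bar p)\Sigma(p)\bigr).
$$
On the other hand, by \eqref{eq:cliff} and \eqref{eq:alg},
$$
m - \Tr B^2 = \Tr(CF) = \tfrac23\bigl(\Tr k + \Tr (A^\top kA)\bigr)
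= \tfrac23(\Tr K_v+\Tr K_w).
$$
Let $\kappa$ be the symmetric bilinear form with $\kappa(X,X)=\Tr K_X$. We have shown that
the equation
$$
\kappa(P,Q) + 3\Tr\bigl(\bar\Sigma(Q)\Sigma(P)\bigr) = \tfrac34(n-2)\<P,Q\>
$$
holds when $P \in V_x$ and $Q=\bar P$. As in the proof of Lemma~\ref{l:iso}(iii), it then
holds on $V_x \times \bar V_x$, and by bilinearity on $\Lambda_x \times \bL_x$.

Take $P=Q=Z$, a unit vector in $\mathcal D_x$. The maps $\Sigma(Z)$ and $\bar\Sigma(Z)$
are identified with the restrictions of $U_Z$ to $\Lambda_1$ and $\bL_1$. So
$2\Tr(\bar\Sigma(Z)\Sigma(Z)) = \Tr U^2$, which equals $\Tr H$ by \eqref{eq:ric}. Also,
$\Tr K_Z \ge 2j-\Tr H$, as $K_Z \ge 0$. Hence
$$
\tfrac34(n-2) = \Tr K_Z + \tfrac32\Tr H \ge 2j + \tfrac12\Tr H \ge \tfrac94 j ,
$$
and the Lemma follows, since $n=d+2j$.
\end{proof}

\begin{lemma}\label{l:upper}
Let $\Gamma = J-J^\top$. For every nonzero $Z \in \mathcal D_x$, the operator $U_Z\Gamma$
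on $\mathcal D_x^\perp$ is symmetric and invertible.
\end{lemma}

\begin{proof}
Let $e, f \in \Lambda_x^\perp$ and $(v,w) \in \cU_x$. The vectors $e_0=\pi_\nu e$ and
$f_0=\pi_\nu f$ are orthogonal to $\nu^-$, which is the image of $A-iI$. So they are
$i$-eigenvectors of $A^\top$, and by \eqref{eq:anti},
$$
\<BCe_0,f_0\> = -\<(A+iI)Be_0,f_0\> = -2i\<Be,f\> .
$$
As $BC$ is symmetric, Lemma~\ref{l:iso}(ii) shows that $\<\n_eP,f\>$ is symmetric in
$e,f$ when $P(x) \in V_x$. By linearity, this is true for every section $P$ of $\Lambda$.
In particular, $\<U_Ze,f\>$ is symmetric on $\Lambda^\perp$.

The subspaces $\Lambda^\perp$ and $\bL^\perp$ are the eigenspaces of $J^\top$ in
$(\mathcal D^\perp)^{\mathbb C}$, with the eigenvalues $-i$ and $i$. For
$e \in \Lambda^\perp$ we have $U_Z\Gamma e = (iI-J)U_Ze$. So $\<U_Z\Gamma e,f\>$ equals
$2i\<U_Ze,f\>$ for $f \in \Lambda^\perp$, and is zero for $f \in \bL^\perp$. Together with
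the conjugate equations, this shows that $U_Z\Gamma$ is symmetric.

The operator $\Gamma$ is invertible, since $J^{-1}\Gamma = I+JJ^\top$. Let $\|Z\|=1$ and
$U=U_Z$. We have $JUJ^{-1} = -U$ and $\Gamma U^\top\Gamma^{-1}=-U$. As $J$ and $\Gamma$
are parallel along the geodesic tangent to $Z$, the same equations hold for $U'$. Then by
\eqref{eq:ric},
\begin{equation}\label{eq:JHJ}
JHJ^{-1} = -U'+U^2 = \Gamma H\Gamma^{-1} .
\end{equation}
So $H$ commutes with $J^{-1}\Gamma$, and hence with $JJ^\top = (J^\top J)^{-1}$. A product
of two commuting positive definite operators is positive definite. Therefore
$JHJ^{-1} = J\bigl(H(J^\top J)^{-1}\bigr)J^\top$ is symmetric and positive definite. By
\eqref{eq:ric} and \eqref{eq:JHJ}, $2U^2 = H+JHJ^{-1}$ is positive definite, so $U$ is
invertible.
\end{proof}

By Lemma~\ref{l:upper} and Fact~\ref{f:ALP}, $d \le \rho(j)+1 \le j+1$, which contradicts
Lemma~\ref{l:lower}. So case (c) is impossible, and Proposition~\ref{p2} is proved. \qed

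\begin{thebibliography}{99}

\bibitem{ALP}
J.F.Adams, P.D.Lax, R.S.Phillips,
On matrices whose real linear combinations are nonsingular,
Proc. Amer. Math. Soc., \textbf{16}(1965), 318 -- 322;
correction, \textbf{17}(1966), 945 -- 947.

\bibitem{Bal}
W.Ballmann,
Nonpositively curved manifolds of higher rank,
Ann. of Math., \textbf{122}(1985), 597 -- 609.

\bibitem{Besse}
A.L.Besse,
Manifolds all of whose geodesics are closed,
(1978), Springer-Verlag.

\bibitem{BS}
K.Burns, R.Spatzier,
Manifolds of nonpositive curvature and their buildings,
Publ. Math. IH\'ES, \textbf{65}(1987), 35 -- 59.

\bibitem{CLMS}
M.Ceki\'c, T.Lefeuvre, A.Moroianu, U.Semmelmann,
On the ergodicity of the frame flow on even-dimensional manifolds,
arXiv:2111.14811.

\bibitem{CNS}
C.Connell, T.Nguyen, R.Spatzier,
Hyperbolic rank rigidity for manifolds of $\frac14$-pinched negative curvature,
Ergodic Theory Dynam. Systems, \textbf{40}(2020), 1194 -- 1216.

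\bibitem{CNS2}
C.Connell, T.Nguyen, R.Spatzier,
Carnot metrics, dynamics and local rigidity,
Ergodic Theory Dynam. Systems, \textbf{42}(2022), 614 -- 664.

\bibitem{Con}
D.Constantine,
$2$-Frame flow dynamics and hyperbolic rank rigidity in nonpositive curvature,
J. Mod. Dyn., \textbf{2}(2008), 719 -- 740; arXiv:0705.1853.

\bibitem{Ham}
U.Hamenst\"adt,
A geometric characterization of negatively curved locally symmetric spaces,
J. Differ. Geom., \textbf{34}(1991), 193 -- 221.

\bibitem{HKLR}
N.J.Hitchin, A.Karlhede, U.Lindstr\"om, M.Ro\v cek,
Hyperk\"ahler metrics and supersymmetry,
Comm. Math. Phys., \textbf{108}(1987), 535 -- 589.

\bibitem{Lin}
S.Lin,
Curvature free rigidity for higher rank three-manifolds,
Indiana Univ. Math. J., \textbf{67}(2018).

\bibitem{McK}
B.McKay,
The Blaschke conjecture and great circle fibrations of spheres,
Amer. J. Math., \textbf{126}(2004), 1155 -- 1191.

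\bibitem{N}
Y.Nikolayevsky,
Osserman manifolds of dimension $8$,
Manuscripta Math., \textbf{115}(2004), 31 -- 53.

\bibitem{SSS}
B.Schmidt, K.Shankar, R.Spatzier,
Positively curved manifolds with large spherical rank,
Comment. Math. Helv., \textbf{91}(2016), 219 -- 251.

\bibitem{ZZ}
H.Zhang, S.Zhang,
Pinching and tensorial rigidity for ergodicity of frame flows,
preprint (2026), arXiv:2608.09600.

\end{thebibliography}
\end{document}
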